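\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\ii}{\sqrt{-1}\,}
\newcommand{\Ahat}{\widehat{A}}
\newcommand{\Rop}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\Osp}{\Omega^{\mathrm{spin}}}
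\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Curvature Operators of Symplectic Manifolds through Spin$^c$ Index Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C20; Secondary 53C27, 53C42, 57R65, 58J20}
\keywords{Curvature operator, Dirac operator, spin$^c$ index, star-scalar curvature, surgery, symplectic manifold, Veronese embedding}

\begin{document}

\begin{abstract}
We prove that complex projective space $\CP^m$, $m\geq2$, carries a metric with $k$-positive curvature operator if and only if $k>m(m-1)$, and that no closed symplectic $2m$-manifold carries one with $k\leq m(m-1)$. The obstructions known before were linear in $m$. The result follows from a vanishing theorem for spin$^c$ indices whose hypothesis involves only the Riemannian curvature, with no condition on the determinant line bundle. The same theorem gives a sharp inequality for Euclidean immersions of symplectic manifolds, attained by the Veronese embedding. Finally, the curvature condition in the vanishing theorem is stable under surgery of codimension four, and we determine which simply connected manifolds of dimension at least five with torsion-free second homology satisfy it.
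\end{abstract}

\maketitle

\section{Introduction}

Deciding how much positive curvature a given closed manifold can support is a basic task of Riemannian geometry. For the curvature operator $\Rop$ of a Riemannian manifold $(M^n,g)$, there is a natural scale on which to measure the answer. If $\lambda_1\leq\lambda_2\leq\cdots$ are its eigenvalues, then $\Rop$ is called \emph{$k$-positive} when $\lambda_1+\dots+\lambda_k>0$ at every point. The condition becomes weaker as $k$ grows. For simply connected closed manifolds of dimension at least five, both ends of the scale are understood. When $k\leq2$ only the sphere occurs, by B\"ohm--Wilking \cite{BW08}. When $k=\binom n2$ the condition is positive scalar curvature, and by Gromov--Lawson \cite{GL80} and Stolz \cite{St92} the only obstruction is the $\alpha$-invariant of spin manifolds.

Between these extremes, the exact threshold has been unknown even for complex projective space.

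\begin{problem}\label{prob:main}
Let $m\geq2$. For which $k$ does $\CP^m$ carry a Riemannian metric with $k$-positive curvature operator? What is the largest $k$ that is excluded on every closed symplectic manifold of dimension $2m$?
\end{problem}

No compatibility between the metric and the symplectic form is assumed. The Fubini--Study metric has $k$-positive curvature operator exactly when $k>m(m-1)$. In the other direction, Petersen--Wink \cite{PW21} proved that $(n-p)$-positivity forces $b_p(M)=0$ for $1\leq p\leq n/2$, which excludes $k\leq2m-2$. Wink \cite{Wi26} has recently shown that such linear thresholds can be raised somewhat. Bettiol--Goodman \cite{BG24} obtained vanishing theorems for twisted $\Ahat$-genera of spin manifolds under conditions that also control the largest eigenvalues of $\Rop$ or of the Ricci tensor, and they point out a similar gap for $\HP^2$. Problem \ref{prob:main} is our formulation of the question left open by these works.

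We solve it by means of a weaker curvature condition. For a skew-symmetric endomorphism $\sigma$ of $T_xM$ and an orthonormal basis $(e_i)$, put
\begin{equation}\label{eq:defect}
\scal^*(\sigma):=\sum_{i,j}R(e_i,e_j,\sigma e_i,\sigma e_j),\qquad
\delta_g(x):=\min_{\|\sigma\|\leq1}\big(\scal(x)-\scal^*(\sigma)\big),
\end{equation}
where $\|\sigma\|$ is the operator norm. When $\sigma$ is an orthogonal complex structure, $\scal^*(\sigma)$ is the classical star-scalar curvature. We call $\delta_g$ the \emph{star defect} of $g$. With $\Delta=d^*d$, our first main result reads as follows.

\begin{theoremA}[Theorem \ref{thm:vanishing}]
Let $M$ be a closed connected manifold of even dimension with a spin$^c$ structure of nonzero index. Then, for every Riemannian metric $g$ on $M$, the lowest eigenvalue of $4\Delta+\delta_g$ is nonpositive. In particular, if $\delta_g\geq0$, then $\delta_g\equiv0$.
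\end{theoremA}

Two special cases are classical. For an almost K\"ahler structure $(g,J)$ one has $\scal^*(J)\geq\scal$, see \cite{AD03}. In dimension four, the statement follows from the Weitzenb\"ock formula for self-dual and anti-self-dual forms, as in Micallef--Wang \cite{MW93}. In higher dimensions, a harmonic two-form of a general metric may be far from compatible with that metric. Indeed, positivity of $\delta_g$ does not force $b_2(M)$ to vanish.

The usual difficulty with spin$^c$ Dirac operators is that the Lichnerowicz formula contains the curvature of the determinant line bundle. One therefore obtains lower bounds for that curvature, as in the systolic inequality of Cecchini--Hirsch--Zeidler \cite{CHZ26}. To remove this term, we let the connection depend on the spinor. The Borsuk--Ulam theorem produces harmonic spinors with uniformly bounded energy whose currents tend weakly to zero. The connections need not converge. However, the rank-one endomorphisms defined by the spinors do, and they are sections of a bundle whose connection depends on the metric alone. The coupling of a connection to a spinor is modelled on Seiberg--Witten theory, and the use of finite-dimensional approximation on Furuta's work \cite{Fu01}. The current is computed with the Gordon decomposition \cite{Go28}.

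Theorem A gives the solution of Problem \ref{prob:main}, together with an extrinsic counterpart. Below, $A$ denotes the second fundamental form and $H=\tr A$.

\begin{corB}[Corollaries \ref{cor:operator} and \ref{cor:immersion}]
Let $M$ be a closed connected manifold of dimension $2m\geq4$ with a spin$^c$ structure of nonzero index, for instance a symplectic manifold, or an almost complex manifold of nonzero Todd genus.
\begin{enumerate}
\item No metric on $M$ has $m(m-1)$-positive curvature operator. In particular, $\CP^m$ has a metric with $k$-positive curvature operator if and only if $k>m(m-1)$.
\item Every immersion of $M$ into a Euclidean space has a point where $|A|^2\geq\frac12|H|^2$. Equality holds at every point of the Veronese embedding of $\CP^m$.
\end{enumerate}
\end{corB}

For $m\geq5$, part (1) cannot be deduced from a vanishing theorem for $b_2$, see Example \ref{ex:betti}. The closest earlier result to part (2) is due to Chow--Wan \cite{CW26}. They prove a sharp extrinsic inequality with the same model when the induced metric is almost Hermitian with harmonic fundamental form. Corollary B makes no assumption on the induced metric.

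We next ask whether positive star defect has further topological consequences. Hoelzel \cite{Ho16} proved a surgery theorem for general curvature conditions. He deduced that the existence part of the Gromov--Lawson--Stolz theorem holds for every open convex invariant cone that contains all nonzero nonnegative curvature operators. Such cones are stable under surgery of codimension three. The condition $\delta_g>0$ lies one step further: it is stable under surgery of codimension four, while the curvature tensor of $S^2\times\R^{n-2}$ lies on its boundary. Our second main result is a classification at this level.

\begin{theoremC}[Theorem \ref{thm:classification}]
Let $M$ be a closed simply connected manifold of dimension $n\geq5$ with $H_2(M;\Z)$ torsion-free. Then $M$ carries a metric of positive star defect if and only if the following two conditions hold:
\begin{enumerate}
\item $\langle e^y\Ahat(M),[M]\rangle=0$ for every $y\in H^2(M;\R)$;
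\item if $M$ is spin, then $\alpha(M)=0$.
\end{enumerate}
\end{theoremC}

On this class of manifolds, Theorem A therefore accounts for the whole difference between positive star defect and positive scalar curvature. We do not treat torsion in $H_2$, nor do we classify the equality cases of Corollary B. These questions are recorded in Section \ref{sec:open}.

\section{Preliminaries}

\subsection{The star defect}
We write $R_{ijkl}=R(e_i,e_j,e_k,e_l)$, with the sign for which $R_{ijij}$ is a sectional curvature. The bivectors $e_i\wedge e_j$, $i<j$, are orthonormal, and $\langle\Rop(e_i\wedge e_j),e_k\wedge e_l\rangle=R_{ijkl}$. Thus $\scal=2\tr\Rop$. For endomorphisms, $|\cdot|$ denotes the Hilbert--Schmidt norm.

Let $\sigma$ be skew-symmetric and $\sigma_{ij}:=\langle\sigma e_i,e_j\rangle$. Then
\begin{equation}\label{eq:star}
\scal^*(\sigma)=\sum_{i,j,k,l}R_{ijkl}\sigma_{ik}\sigma_{jl}=2\tr(\Rop\,\Lambda^2\sigma)=\frac12\sum_{i,j,k,l}R_{ijkl}\sigma_{ij}\sigma_{kl}.
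\end{equation}
The last equality follows by contracting the Bianchi identity $R_{ijkl}+R_{iklj}+R_{iljk}=0$ with $\sigma_{ij}\sigma_{kl}$.

Formula \eqref{eq:defect} defines a function $\delta$ on algebraic curvature tensors. As the minimum of a compact $O(n)$-invariant family of linear functions, it is continuous, concave, positively homogeneous and $O(n)$-invariant. Hence $\{\delta>0\}$ is an open convex $O(n)$-invariant cone. Taking $\sigma=0$ gives $\delta\leq\scal$. Moreover, a product with a flat factor leaves $\delta$ unchanged, because the compression of a skew-symmetric contraction to a subspace is again one.

\begin{example}\label{ex:sphere}
On the unit sphere $S^q$ we have $\scal^*(\sigma)=|\sigma|^2$. Therefore $\delta=q(q-1)-2\lfloor q/2\rfloor$, which vanishes for $q=2$ and is positive for $q\geq3$.
\end{example}

\begin{example}\label{ex:HP2}
Normalise $\HP^2$ to have sectional curvatures in $[1,4]$, and let $J^1,J^2,J^3$ be a quaternionic frame at a point. Then
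\[
R_{ijkl}=g_{ik}g_{jl}-g_{il}g_{jk}+\sum_{a=1}^3\big(J^a_{ik}J^a_{jl}-J^a_{il}J^a_{jk}+2J^a_{ij}J^a_{kl}\big),\qquad\scal=128.
\]
If $\|\sigma\|\leq1$, then $|\sigma|^2\leq8$. The $J^a$ are mutually orthogonal with $|J^a|^2=8$, so \eqref{eq:star} and Bessel's inequality give
\[
\scal^*(\sigma)=|\sigma|^2+\sum_a\langle\sigma,J^a\sigma(J^a)^{-1}\rangle+\sum_a\langle J^a,\sigma\rangle^2\leq8+24+64.
\]
Hence $\HP^2$ has positive star defect.
\end{example}

The next two estimates connect the star defect with the quantities in Corollary B.

\begin{lemma}\label{lem:eigenvalues}
Let $n=2m\geq4$ and $k=m(m-1)$. If $\lambda_1+\dots+\lambda_k\geq0$, then $\delta\geq4(\lambda_1+\dots+\lambda_k)$.
\end{lemma}

\begin{proof}
Let $(\omega_p)$ be an orthonormal eigenbasis of $\Rop$, and let $\|\sigma\|\leq1$. By \eqref{eq:star},
\[
\scal-\scal^*(\sigma)=2\sum_pw_p\lambda_p,\qquad w_p:=1-\langle(\Lambda^2\sigma)\omega_p,\omega_p\rangle\in[0,2].
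\]
Since $\tr\Lambda^2\sigma=\frac12|\sigma|^2\leq m$, we have $\sum_pw_p\geq m(2m-1)-m=2k$. The hypothesis implies $\lambda_k\geq0$, and so
\[
\sum_pw_p\lambda_p=\sum_pw_p(\lambda_p-\lambda_k)+\lambda_k\sum_pw_p\geq2\sum_{p\leq k}(\lambda_p-\lambda_k)+2k\lambda_k=2\sum_{p\leq k}\lambda_p.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:gauss}
The metric induced by an immersion into a Euclidean space satisfies $\delta_g\geq|H|^2-2|A|^2$.
\end{lemma}

\begin{proof}
The Gauss equation gives $\scal=|H|^2-|A|^2$. As $A$ is symmetric and $\sigma$ is skew-symmetric, $\sum_iA(e_i,\sigma e_i)=0$. The Gauss equation therefore also gives
\begin{equation}\label{eq:gauss}
\scal^*(\sigma)=-\sum_{i,j}\langle A(e_i,\sigma e_j),A(\sigma e_i,e_j)\rangle.
\end{equation}
For $\|\sigma\|\leq1$, this is at most $|A|^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Spin$^c$ Dirac operators}\label{sec:dirac}
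Our reference for this material is \cite{LM89}. Let $(M^{2m},g)$ be a closed spin$^c$ manifold with spinor bundle $S=S^+\oplus S^-$. Hermitian products are linear in the first variable, and we identify vectors with one-forms. Clifford multiplication by a real vector is skew-Hermitian, and $v\cdot v\cdot\psi=-|v|^2\psi$.

Fix a unitary connection on the determinant line bundle. Let $\nabla$ be the resulting connection on $S$, and $D=\sum_ie_i\nabla_i$ its Dirac operator. By the Lichnerowicz formula, $D^2-\nabla^*\nabla$ has order zero. Hence there is a constant $C_0$ such that, in $L^2$-norms,
\begin{equation}\label{eq:garding}
\|\nabla\psi\|_2^2-\|D\psi\|_2^2\leq C_0\|\psi\|_2^2,\qquad\psi\in C^\infty(S).
\end{equation}
The curvature of $\nabla$ on the pair $(e_i,e_j)$ is the sum of a scalar and of
\begin{equation}\label{eq:Omega}
\Omega_{ij}:=-\frac14\sum_{k,l}R_{ijkl}e_ke_l,\qquad\text{where}\qquad\frac12\sum_{i,j}e_ie_j\Omega_{ij}=\frac14\scal.
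\end{equation}

For any closed oriented manifold, define a polynomial on $H^2(M;\R)$ by
\[
P_M(y):=\langle e^y\Ahat(M),[M]\rangle.
\]
If $c$ is the first Chern class of the determinant line bundle, the Atiyah--Singer theorem says that $D:C^\infty(S^+)\to C^\infty(S^-)$ has index $\ind D=P_M(c/2)$.

\begin{lemma}\label{lem:index}
A closed connected spin$^c$ manifold $M^{2m}$ has a spin$^c$ structure of nonzero index if and only if $P_M\neq0$. This holds if $M$ is symplectic, or almost complex with nonzero Todd genus.
\end{lemma}

\begin{proof}
Twisting by a line bundle with first Chern class $x$ changes the index to $P_M(c/2+x)$, and a polynomial that vanishes on a translate of a full lattice is zero. An almost complex manifold has a canonical spin$^c$ structure, whose index is the Todd genus. A symplectic manifold is almost complex, and the top homogeneous part $\langle y^m,[M]\rangle/m!$ of $P_M$ is nonzero on the symplectic class.
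\end{proof}

\subsection{Rank-one endomorphisms of the spinor bundle}
Give $\End(S)$ the inner product $\re\tr(\Psi\Phi^*)$ and the induced connection, again written $\nabla$. This connection does not depend on the one chosen on the determinant line bundle, and its curvature is $[\Omega_{ij},\,\cdot\,]$. Left Clifford multiplication defines a Dirac operator $\DD\Psi:=\sum_ie_i\nabla_i\Psi$, whose Weitzenb\"ock formula reads
\begin{equation}\label{eq:weitzenbock}
\|\DD\Psi\|_2^2=\|\nabla\Psi\|_2^2+\int_M\langle\mathcal W\Psi,\Psi\rangle,\qquad\mathcal W\Psi:=\frac12\sum_{i,j}e_ie_j[\Omega_{ij},\Psi].
\end{equation}
By density, it holds for all sections of Sobolev class $W^{1,2}$.

For $\xi,\varphi\in S_x$, let $\xi\otimes\varphi^*$ be the endomorphism $\chi\mapsto\langle\chi,\varphi\rangle\xi$. We denote by $\mathcal C\subset\End(S)$ the closed subset with fibres
\[
\mathcal C_x:=\{u\,\varphi\otimes\varphi^*:\ u\geq0,\ \varphi\in S_x,\ |\varphi|=1\}.
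\]
For $\Psi\in\mathcal C_x$ we have $u=\tr\Psi=|\Psi|$ and $\Psi^2=u\Psi$.

\begin{lemma}\label{lem:algebra}
Let $\varphi\in S_x$ be a unit spinor and $\pi=\varphi\otimes\varphi^*$. Then:
\begin{enumerate}
\item $\big|\sum_i(e_i\varphi)\otimes\xi_i^*\big|^2\leq2\sum_i|\xi_i|^2$ for all $\xi_1,\dots,\xi_{2m}\in S_x$;
\item $\langle\mathcal W\pi,\pi\rangle\geq\frac14\delta_g(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Clifford relations, the Gram matrix $G_{ij}=\langle e_i\varphi,e_j\varphi\rangle$ has the form $G=I+\ii(\sigma_{ij})$, with $\sigma$ real and skew-symmetric. The spectrum of $\ii\sigma$ is symmetric about zero and $G\geq0$. Hence $\|\sigma\|\leq1$ and $G\leq2I$.

For (1), let $T,\Xi:\C^{2m}\to S_x$ send the $i$-th basis vector to $e_i\varphi$ and $\xi_i$, respectively. The endomorphism in (1) is $T\Xi^*$, and $|T\Xi^*|^2\leq\|T\|^2|\Xi|^2=\|G\|\,|\Xi|^2\leq2|\Xi|^2$.

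For (2), note that $\langle e_ie_j\varphi,\varphi\rangle=\ii\sigma_{ij}$ when $i\neq j$. From \eqref{eq:Omega} and \eqref{eq:star} we obtain
\begin{align*}
\langle\mathcal W\pi,\pi\rangle&=\frac14\scal-\frac12\re\sum_{i,j}\langle e_ie_j\varphi,\varphi\rangle\langle\Omega_{ij}\varphi,\varphi\rangle\\
&=\frac14\scal-\frac18\sum_{i,j,k,l}R_{ijkl}\sigma_{ij}\sigma_{kl}=\frac14\big(\scal-\scal^*(\sigma)\big).\qedhere
\end{align*}
\end{proof}

\section{Star defect and spin$^c$ indices}

The purpose of this section is to prove Theorem A and to derive Corollary B. Throughout, $(M^{2m},g)$ is closed and connected, with a spin$^c$ structure of nonzero index and a fixed connection $\nabla$ as in Section \ref{sec:dirac}. Exchanging the roles of $S^+$ and $S^-$ if necessary, we assume that $\ind D>0$.

For a smooth real one-form $a$, put
\[
\nabla^a:=\nabla+\ii a,\qquad D_a\psi:=\sum_ie_i\nabla^a_i\psi=D\psi+\ii a\cdot\psi.
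\]
The operator $D_a$ is formally self-adjoint on $S$. The \emph{current} of a pair $(a,\psi)$ is the real one-form
\[
\beta(v):=\im\langle\nabla^a_v\psi,\psi\rangle.
\]
For a harmonic spinor, the current can be tested without differentiating $\psi$ and without reference to $a$. This is the weak form of the Gordon decomposition.

\begin{lemma}\label{lem:gordon}
If $\psi$ is smooth and $D_a\psi=0$, then for every smooth real one-form $b$,
\[
\int_M\langle\beta,b\rangle=q_\psi(b),\qquad\text{where}\quad q_\psi(b):=\frac12\im\int_M\langle db\cdot\psi,\psi\rangle.
\]
\end{lemma}

\begin{proof}
The Leibniz rule and the Clifford relations give
\[
D_a(b\cdot\psi)+b\cdot D_a\psi=(db+d^*b)\cdot\psi-2\nabla^a_b\psi.
\]
Pair with $\psi$ and integrate. The left side contributes zero, since $D_a$ is formally self-adjoint and $D_a\psi=0$. As $d^*b$ is a real function, the imaginary part of the resulting identity is the claim.
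\end{proof}

Fix an $L^2$-orthonormal basis $b_1,b_2,\dots$ of real one-forms consisting of eigenforms of the Hodge Laplacian. Its linear span is uniformly dense in the space of smooth one-forms.

\begin{prop}\label{prop:approximate}
For every $N\geq1$, there are a smooth real one-form $a_N$ and a smooth section $\psi_N$ of $S^+$ with $\|\psi_N\|_2=1$ and $D_{a_N}\psi_N=0$, whose current $\beta_N$ satisfies
\begin{equation}\label{eq:apriori}
\|\nabla^{a_N}\psi_N\|_2^2+2N\sum_{\nu=1}^N\Big(\int_M\langle\beta_N,b_\nu\rangle\Big)^2\leq C_0.
\end{equation}
\end{prop}

\begin{proof}
Fix $N$. For $\psi\in L^2(S^+)$ define
\[
a(\psi):=-N\sum_{\nu=1}^Nq_\psi(b_\nu)\,b_\nu.
\]
This is a continuous map from $L^2(S^+)$ to a finite-dimensional space of smooth forms. It is bounded on the unit sphere, and $a(-\psi)=a(\psi)$. We first solve the equation $D_{a(\psi)}\psi=0$.

For $\Lambda>0$, let $E^\pm_\Lambda$ be the sum of the eigenspaces of $D^2$ on $S^\pm$ with eigenvalue at most $\Lambda$, and let $\Pi_\Lambda$ be the orthogonal projection onto $E^-_\Lambda$. Then $D(E^+_\Lambda)\subset E^-_\Lambda$, and $\dim E^+_\Lambda-\dim E^-_\Lambda=\ind D>0$. The map
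\[
\psi\longmapsto D\psi+\Pi_\Lambda\big(\ii a(\psi)\cdot\psi\big)
\]
is continuous and odd, from the unit sphere of $E^+_\Lambda$ to the space $E^-_\Lambda$ of smaller dimension. By the Borsuk--Ulam theorem, it has a zero $\chi_\Lambda$. Since $\|D\chi_\Lambda\|_2\leq\sup_M|a(\chi_\Lambda)|$ is bounded independently of $\Lambda$, inequality \eqref{eq:garding} bounds $\chi_\Lambda$ in $W^{1,2}$.

Along a sequence $\Lambda\to\infty$, the spinors $\chi_\Lambda$ converge weakly in $W^{1,2}$ and strongly in $L^2$ to some $\psi$ with $\|\psi\|_2=1$. Then $a(\chi_\Lambda)\to a:=a(\psi)$ uniformly, and $\Pi_\Lambda$ tends strongly to the identity. Therefore $D_a\psi=0$. As $a$ is smooth, so is $\psi$, by elliptic regularity.

It remains to prove the estimate. Let $\beta$ be the current of $(a,\psi)$. At every point,
\begin{equation}\label{eq:cancel}
|\nabla\psi|^2=|\nabla^a\psi|^2-2\langle a,\beta\rangle+|a|^2|\psi|^2,\qquad|D\psi|^2=|a\cdot\psi|^2=|a|^2|\psi|^2.
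\end{equation}
The terms $|a|^2|\psi|^2$ cancel in \eqref{eq:garding}, which leaves
\[
\|\nabla^a\psi\|_2^2-2\int_M\langle a,\beta\rangle\leq C_0.
\]
By Lemma \ref{lem:gordon} and the definition of $a(\psi)$,
\[
-\int_M\langle a,\beta\rangle=N\sum_{\nu=1}^N\Big(\int_M\langle\beta,b_\nu\rangle\Big)^2.
\]
Thus $(a_N,\psi_N):=(a,\psi)$ has the required properties.
\end{proof}

Estimate \eqref{eq:apriori} gives no bound on $a_N$ that is uniform in $N$. We therefore pass to the limit in $\End(S)$, on which all the connections $\nabla^{a_N}$ induce the same connection.

\begin{prop}\label{prop:limit}
There is a section $\Psi\in W^{1,2}(\End(S))$ with $\|\Psi\|_2=1$ such that, almost everywhere,
\begin{equation}\label{eq:limit}
\Psi\in\mathcal C\qquad\text{and}\qquad(\DD\Psi)\Psi=0.
\end{equation}
\end{prop}

\begin{proof}
Let $(a_N,\psi_N)$ be as in Proposition \ref{prop:approximate}, and put $u_N:=|\psi_N|$. Where $\psi_N\neq0$, define
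\[
\Psi_N:=u_N^{-1}\,\psi_N\otimes\psi_N^*,\qquad\theta_N:=u_N^{-1}\beta_N,
\]
and extend both by zero. The map $\psi\mapsto\psi\otimes\psi^*/|\psi|$ is smooth away from the origin and positively homogeneous of degree one. Hence $\Psi_N$ is a Lipschitz section of $\mathcal C$, and $\nabla\Psi_N=0$ almost everywhere on its zero set. Also $|\Psi_N|=u_N$ and $\beta_N=u_N\theta_N$.

At a point where $\psi_N\neq0$, write $\psi_N=u_N\varphi$. Splitting the covariant derivative into its components parallel and orthogonal to $\varphi$ gives
\[
\nabla^{a_N}_i\psi_N=\big(\partial_iu_N+\ii\theta_N(e_i)\big)\varphi+\xi_i,\qquad\langle\xi_i,\varphi\rangle=0.
\]
By the Leibniz rule,
\[
\nabla_i\Psi_N=(\partial_iu_N)\,\varphi\otimes\varphi^*+\xi_i\otimes\varphi^*+\varphi\otimes\xi_i^*.
\]
These two formulas and \eqref{eq:apriori} imply
\begin{equation}\label{eq:bounds}
\|\nabla\Psi_N\|_2^2+\|\theta_N\|_2^2\leq2\|\nabla^{a_N}\psi_N\|_2^2\leq2C_0.
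\end{equation}
Moreover, $(\nabla_i\Psi_N)\Psi_N=u_N\big((\partial_iu_N)\varphi+\xi_i\big)\otimes\varphi^*$. The equation $D_{a_N}\psi_N=0$ says that $\sum_ie_i\big((\partial_iu_N)\varphi+\xi_i\big)=-\ii\theta_N\cdot\varphi$. Consequently,
\begin{equation}\label{eq:approx}
(\DD\Psi_N)\Psi_N=-\ii\theta_N\cdot\Psi_N
\end{equation}
almost everywhere on $M$, since both sides vanish where $\psi_N=0$.

By \eqref{eq:bounds} and Rellich's theorem, we may pass to a subsequence along which $\Psi_N\to\Psi$ weakly in $W^{1,2}$, strongly in $L^2$ and almost everywhere, while $\theta_N\to\theta$ weakly in $L^2$. Then $\|\Psi\|_2=1$, the section $\Psi$ takes values in $\mathcal C$, and $u_N\to u:=|\Psi|$ in $L^2$.

The product of a weakly and a strongly convergent sequence in $L^2$ converges in the sense of distributions to the product of the limits. Thus $\beta_N\to u\theta$, and \eqref{eq:approx} yields
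\[
(\DD\Psi)\Psi=-\ii\theta\cdot\Psi.
\]
For fixed $\nu$ and $N\geq\nu$, estimate \eqref{eq:apriori} gives $|\int_M\langle\beta_N,b_\nu\rangle|^2\leq C_0/(2N)$. The integrable form $u\theta$ is therefore orthogonal to every $b_\nu$, so $u\theta=0$. Hence $\theta\cdot\Psi=0$, which proves \eqref{eq:limit}.
\end{proof}

We can now prove the vanishing theorem. No further regularity of $\Psi$ is needed.

\begin{theorem}\label{thm:vanishing}
Let $(M^{2m},g)$ be a closed connected Riemannian manifold with a spin$^c$ structure of nonzero index. Then there is $u\in W^{1,2}(M)$ with $\|u\|_2=1$ and
\begin{equation}\label{eq:main}
\int_M\big(4|du|^2+\delta_g\,u^2\big)\leq0.
\end{equation}
In particular, if $\delta_g\geq0$, then $\delta_g\equiv0$.
\end{theorem}

\begin{proof}
Let $\Psi$ be given by Proposition \ref{prop:limit}, and put $u:=\tr\Psi=|\Psi|$. We claim that
\begin{equation}\label{eq:kato}
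|\DD\Psi|^2\leq|\nabla\Psi|^2-|du|^2
\end{equation}
almost everywhere. On the zero set of $\Psi$, all three terms vanish almost everywhere.

Elsewhere, write $\Psi=u\pi$ with $\pi=\varphi\otimes\varphi^*$. The Leibniz rule holds for products of $W^{1,2}$ sections. Applied to $\Psi^2=u\Psi$, it gives
\[
(\nabla_i\Psi)\Psi+\Psi\nabla_i\Psi=(\partial_iu)\Psi+u\nabla_i\Psi.
\]
Multiplying on both sides by $1-\pi$, we find $(1-\pi)(\nabla_i\Psi)(1-\pi)=0$. Since $\nabla_i\Psi$ is Hermitian with trace $\partial_iu$, there are spinors $\xi_i$ orthogonal to $\varphi$ such that
\[
\nabla_i\Psi=(\partial_iu)\pi+\xi_i\otimes\varphi^*+\varphi\otimes\xi_i^*,\qquad|\nabla\Psi|^2=|du|^2+2\sum_i|\xi_i|^2.
\]
By \eqref{eq:limit}, $(\DD\Psi)\pi=0$. Therefore
\[
\DD\Psi=(\DD\Psi)(1-\pi)=\sum_i(e_i\varphi)\otimes\xi_i^*,
\]
and \eqref{eq:kato} follows from Lemma \ref{lem:algebra}(1).

Inserting \eqref{eq:kato} into \eqref{eq:weitzenbock} and using Lemma \ref{lem:algebra}(2), we obtain
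\[
0\geq\int_M\big(|du|^2+\langle\mathcal W\Psi,\Psi\rangle\big)\geq\int_M\Big(|du|^2+\frac14\delta_g\,u^2\Big).
\]
This is \eqref{eq:main}. If $\delta_g\geq0$, it forces $u$ to be a nonzero constant, and then the continuous function $\delta_g$ vanishes identically.
\end{proof}

By Lemma \ref{lem:index}, the next two results apply to closed symplectic manifolds, and to closed almost complex manifolds of nonzero Todd genus.

\begin{cor}\label{cor:operator}
Let $M^{2m}$, $m\geq2$, be a closed connected manifold with a spin$^c$ structure of nonzero index. If a metric on $M$ satisfies $\lambda_1+\dots+\lambda_{m(m-1)}\geq0$ everywhere, then this sum vanishes identically. In particular, $\CP^m$ has a metric with $k$-positive curvature operator if and only if $k>m(m-1)$.
\end{cor}

\begin{proof}
The first assertion follows from Theorem \ref{thm:vanishing} and Lemma \ref{lem:eigenvalues}, and it excludes every $k\leq m(m-1)$. The curvature operator of the Fubini--Study metric is positive definite on $\mathfrak u(m)\subset\Lambda^2\R^{2m}$, and vanishes on the orthogonal complement, which has dimension $m(m-1)$. It is thus $k$-positive for every larger $k$.
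\end{proof}

\begin{cor}\label{cor:immersion}
Let $M^{2m}$ be a closed connected manifold with a spin$^c$ structure of nonzero index. If an immersion of $M$ into a Euclidean space satisfies $|A|^2\leq\frac12|H|^2$ everywhere, then equality holds everywhere.
\end{cor}

\begin{proof}
Lemma \ref{lem:gauss} gives $\delta_g\geq|H|^2-2|A|^2\geq0$, and Theorem \ref{thm:vanishing} gives $\delta_g\equiv0$.
\end{proof}

The first example below shows that the constant $\frac12$ is optimal. The second explains why the second Betti number alone cannot yield Corollary \ref{cor:operator}.

\begin{example}[The Veronese embedding]\label{ex:veronese}
Embed $\CP^m$ into the Hermitian matrices by $[z]\mapsto zz^*$, where $|z|=1$. The induced metric is a Fubini--Study metric. For a tangent vector represented by $v\perp z$, differentiating twice along a geodesic gives $A(v,v)=2(vv^*-|v|^2zz^*)$. Hence $A(J\cdot,J\cdot)=A$, and \eqref{eq:gauss} gives $\scal^*(J)=|A|^2$. Since the metric is K\"ahler, $\scal^*(J)=\scal=|H|^2-|A|^2$. Thus $|A|^2=\frac12|H|^2$.
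\end{example}

\begin{example}\label{ex:betti}
The product of round metrics on $S^2\times S^{2m-2}$ has nonnegative curvature operator with kernel of dimension $4m-4$. It is therefore $m(m-1)$-positive for $m\geq5$, although $b_2\neq0$. In accordance with Corollary \ref{cor:operator}, the polynomial $P_M$ of this manifold is zero.
\end{example}

\section{Star defect and surgery}

We now turn to the construction of metrics of positive star defect. The argument follows the strategy of Gromov--Lawson and Stolz, and rests on the following two results.

\begin{theorem}[{Hoelzel \cite[Theorem A]{Ho16}}]\label{thm:hoelzel}
Let $C$ be an open convex $O(n)$-invariant cone of algebraic curvature tensors that contains the curvature tensor of $S^{c-1}\times\R^{n-c+1}$, where $3\leq c\leq n$. If an $n$-manifold has a metric with curvature in $C$, then so does every manifold obtained from it by a surgery of codimension at least $c$.
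\end{theorem}

By Example \ref{ex:sphere}, this applies to the cone $\{\delta>0\}$ with $c=4$.

For a CW complex $Z$, let $\alpha:\Osp_*(Z)\to ko_*(Z)$ be the Atiyah--Bott--Shapiro map to connective real $K$-homology. Let $T_*(Z)\subset\Osp_*(Z)$ be the subgroup of classes $[E\to V\to Z]$, where $E\to V$ is a bundle over a closed spin manifold with fibre $\HP^2$ and structure group the isometry group $PSp(3)$.

\begin{theorem}[Stolz \cite{St92,St94}, Kreck--Stolz \cite{KS93}]\label{thm:stolz}
The kernel of $\alpha:\Osp_*\to ko_*$ is $T_*(\mathrm{pt})$. For every CW complex $Z$, the kernel of $\alpha:\Osp_*(Z)\to ko_*(Z)$ agrees with $T_*(Z)$ after localisation at the prime $2$.
\end{theorem}

We also need three standard facts, for which we include short proofs.

\begin{lemma}\label{lem:bundles}
Let $E\to V$ be a fibre bundle of closed manifolds whose fibre $(F,g_F)$ has positive star defect, and whose structure group acts by isometries. Then $E$ has a metric of positive star defect.
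\end{lemma}

\begin{proof}
Choose a principal connection and a metric $g_V$. Let $g_t$ be the connection metric with totally geodesic fibres isometric to $(F,g_F)$ and base metric $t^2g_V$. As $t\to\infty$, the curvature of the base, the O'Neill tensor and its covariant derivative tend uniformly to zero. By O'Neill's formulas \cite[Chapter 9]{Be87}, the curvature tensor of $g_t$ in adapted orthonormal frames approaches that of $F\times\R^{\dim V}$ uniformly. Since $\delta$ is continuous and is unchanged by flat factors, $\delta_{g_t}>0$ for large $t$.
\end{proof}

\begin{lemma}\label{lem:kernel}
If $Z$ is a CW complex of finite type with cells only in even dimensions, then the kernel of $\alpha:\Osp_*(Z)\to ko_*(Z)$ is contained in $T_*(Z)$.
\end{lemma}

\begin{proof}
Let $\alpha(z)=0$. By Theorem \ref{thm:stolz}, an odd multiple of $z$ lies in $T_*(Z)$. It remains to find a power of $2$ with the same property.

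The rings $\Osp_*[\frac12]$ and $ko_*[\frac12]$ are concentrated in degrees divisible by four, so the Atiyah--Hirzebruch spectral sequences of $Z$ for both theories collapse. Choose classes $z_p\in\Osp_*(Z)[\frac12]$ that lift a homogeneous basis of $H_*(Z;\Z[\frac12])$. They form a basis over $\Osp_*[\frac12]$, and the classes $\alpha(z_p)$ form a basis of $ko_*(Z)[\frac12]$ over $ko_*[\frac12]$. Writing $z=\sum_pc_pz_p$, we get $\alpha(c_p)=0$, and hence $c_p\in T_*(\mathrm{pt})[\frac12]$. Since $T_*(\mathrm{pt})\cdot\Osp_*(Z)\subset T_*(Z)$, it follows that $2^lz\in T_*(Z)$ for some $l$.
\end{proof}

\begin{lemma}\label{lem:torsionfree}
If $Y$ is a pointed CW complex with cells only in even dimensions, then $\widetilde{ko}_*(\CP^\infty\wedge Y)$ is torsion-free.
\end{lemma}

\begin{proof}
Let $x$ generate $H^2(\CP^\infty;\Z/2)$. Since $Sq^2x^{2l-1}=x^{2l}$, the quotient $\CP^{2l}/\CP^{2l-2}$ is stably $\Sigma^{4l-2}C\eta$, where $C\eta$ is the cone of the stable Hopf map. By Wood's theorem $ko\wedge C\eta\simeq ku$, see \cite{Ma16}. Also, $\widetilde{ku}_*(Y)$ is free abelian and concentrated in even degrees. The long exact sequences of the pairs now show, by induction on $l$, that the same holds for $\widetilde{ko}_*(\CP^{2l}\wedge Y)$. The claim follows by passing to the colimit.
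\end{proof}

Combining these tools with Theorem \ref{thm:vanishing} gives the classification.

\begin{theorem}\label{thm:classification}
Let $M$ be a closed simply connected manifold of dimension $n\geq5$ with $H_2(M;\Z)$ torsion-free. Then $M$ has a metric of positive star defect if and only if $P_M=0$ and, in case $M$ is spin, $\alpha(M)=0$.
\end{theorem}

\begin{proof}
Since $H_2(M;\Z)$ is free, reduction $H^2(M;\Z)\to H^2(M;\Z/2)$ is onto. In particular, $M$ is spin$^c$.

($\Rightarrow$) For odd $n$, the polynomial $P_M$ vanishes for degree reasons. For even $n$, it vanishes by Theorem \ref{thm:vanishing} and Lemma \ref{lem:index}. As $\scal\geq\delta_g>0$, Hitchin's theorem \cite{Hi74} gives $\alpha(M)=0$ in the spin case.

($\Leftarrow$) We begin with the low dimensions. If $n=5$, then by Barden's classification \cite{Ba65}, $M$ is a sphere or a connected sum of linear $S^3$-bundles over $S^2$. If $n=6$, then all homology groups of $M$ are torsion-free, and
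\[
P_M(y)=\Big\langle\frac{y^3}{6}-\frac{y\,p_1(M)}{24},[M]\Big\rangle.
\]
Hence the cubic form on $H^2$ and the class $p_1$ both vanish. By Wall and Jupp \cite{Wa66,Ju73}, $M$ is determined up to diffeomorphism by $b_3$, $H^2$, the cubic form, $p_1$ and $w_2$. It is therefore a sphere, or a connected sum of copies of $S^3\times S^3$ and of linear $S^4$-bundles over $S^2$. In both dimensions, Example \ref{ex:sphere}, Lemma \ref{lem:bundles} and Theorem \ref{thm:hoelzel} provide the metric.

Assume from now on that $n\geq7$. Let $r=b_2(M)$ and $X=(\CP^\infty)^r$. Choose a map $f:M\to X$ inducing an isomorphism on $H_2$, and a complex line bundle $L\to X$ with $f^*w_2(L)=w_2(M)$. If $M$ is spin, we take $L$ trivial. Otherwise $w_2(M)$ is the reduction of a primitive integral class, and we arrange that $L$ is the Hopf bundle of the first factor.

Let $\Omega_n(X,L)$ be the bordism group of closed $n$-manifolds $N$ with a map $h:N\to X$ and a spin structure on $TN\oplus h^*L$. Let $Z$ be the Thom space of $L$, which has finite type and cells only in even dimensions. Taking the transverse preimage of the zero section defines a homomorphism
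\[
\tau:\Osp_{n+2}(Z)\longrightarrow\Omega_n(X,L).
\]
By the Pontryagin--Thom construction, its restriction to the reduced group is an isomorphism. Let $z$ be the reduced class with $\tau(z)=[M,f]$.

We claim that $\alpha(z)=0$. The Pontryagin character embeds $ko_{n+2}(Z)\otimes\Q$ into $H_*(Z;\Q)$, and sends $\alpha[V,h]$ to $h_*(\Ahat(V)\cap[V])$. Every reduced rational cohomology class of $Z$ is the product of the Thom class with some $y\in H^*(X;\Q)$. Its pairing with the image of $\alpha(z)$ is
\[
\big\langle f^*\big(y\,\Ahat(L)\big)\,\Ahat(M),[M]\big\rangle.
\]
This number is zero, because $H^*(X;\Q)$ is spanned by powers of classes of degree two, and every homogeneous part of $P_M$ vanishes. Thus $\alpha(z)$ is a torsion element of $\widetilde{ko}_{n+2}(Z)$.

If $M$ is not spin, then $Z\simeq\CP^\infty\wedge\big((\CP^\infty)^{r-1}\big)_+$, and the claim follows from Lemma \ref{lem:torsionfree}. If $M$ is spin, then $Z=\Sigma^2X_+$ and
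\[
\widetilde{ko}_{n+2}(Z)\cong ko_n(\mathrm{pt})\oplus\widetilde{ko}_n(X).
\]
The first component of $\alpha(z)$ is $\alpha(M)=0$. The second summand is torsion-free by Lemma \ref{lem:torsionfree}, since $X$ splits stably into a wedge of smash powers of $\CP^\infty$. This proves the claim.

By Lemma \ref{lem:kernel}, $z$ is represented by a composition $E\to V\to Z$, where $E\to V$ is an $\HP^2$-bundle with isometric structure group. Make $V\to Z$ transverse to the zero section, and let $N$ be the restriction of $E$ to the preimage. Then $N$, which may be empty, represents $\tau(z)=[M,f]$. By Example \ref{ex:HP2} and Lemma \ref{lem:bundles}, it has a metric of positive star defect.

Finally, we transfer this metric to $M$. The group $\Omega_n(X,L)$ is the bordism group associated with $B=B\mathrm{Spin}\times X\to BO$, the map classifying the sum of the universal bundle and $L$. The space $B$ is simply connected and of finite type, with $\pi_3(B)=0$. The structure map $M\to B$ induces an isomorphism on $\pi_2$. Let $W$ be a $B$-bordism between $N$ and $M$. Since $\dim W\geq8$, surgery below the middle dimension in the interior of $W$ makes $W\to B$ $4$-connected, see \cite[Section 3]{Kr99}. Then $\pi_i(W)\cong\pi_i(B)$ for $i\leq3$, so the pair $(W,M)$ is $3$-connected.

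Wall's theorem \cite{Wa71} states that a cobordism which is $l$-connected relative to one end, with $l\leq\dim W-4$, has a handle decomposition on that end with no handles of index at most $l$. Thus $W$ is built from $M\times[0,1]$ with handles of index at least four. Reading the decomposition backwards, $M$ is obtained from the disjoint union of $N$ and finitely many copies of $S^n$ by surgeries of codimension at least four. Theorem \ref{thm:hoelzel} completes the proof.
\end{proof}

\begin{remark}
In odd dimensions $P_M$ always vanishes. For the manifolds in Theorem \ref{thm:classification}, the existence of a metric of positive star defect is then equivalent to that of a metric of positive scalar curvature. In every even dimension $2m\geq6$, the two existence problems are separated by $\CP^m$.
\end{remark}

\section{Open problems}\label{sec:open}

We end with three questions that our arguments leave unanswered.

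\begin{enumerate}
\item What are the equality cases of Corollaries \ref{cor:operator} and \ref{cor:immersion}? When $\delta_g\geq0$, the proof of Theorem \ref{thm:vanishing} yields a $W^{1,2}$ field of rank-one projections with equality in \eqref{eq:kato}. Is this field smooth? In particular, are the standard embeddings of compact Hermitian symmetric spaces the only immersions with equality in Corollary \ref{cor:immersion}?

\item Does Theorem \ref{thm:classification} extend to manifolds with torsion in $H_2$? Such manifolds need not be spin$^c$, and Lemma \ref{lem:torsionfree} is no longer available. One would have to decide whether the torsion in the twisted $ko$-homology of $K(H_2,2)$ gives new obstructions.

\item For which $k$ does $\HP^m$ carry a metric with $k$-positive curvature operator? A natural approach is to twist the Dirac operator with bundles associated to an $Sp(1)$-connection. However, the identity $|a\cdot\psi|=|a||\psi|$ in \eqref{eq:cancel} acquires a commutator term for nonabelian connections, so the a priori estimate \eqref{eq:apriori} would need a substitute.
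\end{enumerate}

\end{document}
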